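# Graph flows are trivial: in finite dimensions, quantization does not depend on the associator

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every degree zero cocycle of Kontsevich's graph complex gives a trivial deformation of every polynomial, formal or real-analytic Poisson structure, in every dimension. Consequently, all stable formality morphisms give equivalent star products on affine space and on the formal disc. Using the recently proved Deligne–Drinfeld conjecture, we deduce that all universal quantizations of a finite-dimensional Lie bialgebra are isomorphic.

## 1. Introduction

Let $k$ be a field of characteristic zero. A degree zero cocycle $\gamma$ in Kontsevich's graph complex $\mathsf{GC}_2$ assigns to each Poisson bivector $\pi$ on an affine space an infinitesimal deformation $\gamma(\pi)$ [K1]. The first example is the tetrahedron. Willwacher proved that $H^0(\mathsf{GC}_2)$ is the Grothendieck–Teichmüller Lie algebra $\mathfrak{grt}_1$ [W1].

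This Lie algebra measures the ambiguity of quantization. Up to homotopy, its group acts freely and transitively on stable formality morphisms [D] and on normalized universal quantizations of Lie bialgebras [MW2]. Up to rescaling, it also gives the derivations of the properad of Lie bialgebras [MW1] and the deformations of the map to its polydifferential version [Wo].

These theorems classify universal formulas. They leave open whether the action ever changes an individual Poisson structure or Lie bialgebra. Dolgushev, Rogers and Willwacher noted that they knew no ungraded Poisson structure with a nontrivial action [DRW]. Kiselev posed the problem of finding one or explaining why none exists [Ki, §7].

### Previous results

To my knowledge, the best results were the following.

* The tetrahedral flow is trivial in dimension two [K1, B]. So are the flows of the next two wheel cocycles [KJS].
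* The tetrahedral flow is trivial for Nambu determinant brackets in dimensions three and four [BK, JSK].
* The action preserves the Poisson cohomology algebra [AM].
* The Etingof–Kazhdan quantization [EK] is independent of the associator for Kac–Moody algebras and for nondegenerate triangular Lie bialgebras (see the introduction of [E]).

In the other direction, there is no dimension-independent graph formula trivializing the tetrahedral flow (see [Ki, §7]), and different associators give non-isomorphic quantization *functors* [T].

### New results

A **chart** is a regular Noetherian domain $R$ containing $k$, together with elements $x^1,\dots,x^n$ and commuting $k$-derivations $\partial_1,\dots,\partial_n$, such that $\partial_ix^j=\delta_i^j$ and:

**(J)** For every maximal ideal $\mathfrak m$, the map $\mathfrak m/\mathfrak m^2\to(R/\mathfrak m)^n$, $f\mapsto(\partial_if)$, is injective.

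Examples are $k[x]$, domains étale over $k[x]$, and $k[[x]]$. Another is the ring of germs of analytic functions along a closed real cube or complex polydisc, which is Noetherian by [F]. Put $T_R=\bigoplus R\,\partial_i$.

**Theorem A.** *Let $\gamma$ be a degree zero cocycle of $\mathsf{GC}_2$ with finitely many terms. Let $\pi\in\Lambda^2T_R$ be a Poisson structure on a chart. Then*
$$\gamma(\pi)=[\pi,\eta]\quad\text{for some }\eta\in T_R.$$
*One can choose $\eta$ to annihilate every coordinate $x^i$ that is a Casimir function. A global analytic $\eta$ also exists for every analytic Poisson structure on a real-analytic or Stein manifold with an affine atlas.*

**Theorem B.** *On any chart, $\mathrm{GRT}_1$ acts trivially on gauge equivalence classes of formal Poisson structures $\pi\in\hbar\Lambda^2T_R[[\hbar]]$. Any two stable formality morphisms assign equivalent star products to $\pi$.*

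**Theorem C.** *Let $\mathfrak g$ be a finite-dimensional Lie bialgebra over $k$. Every deformation of $\mathfrak g$ over $k[[\hbar]]$ induced by $\mathrm{GRT}_1$ is trivial, and all universal quantizations of $\mathfrak g$ are isomorphic Hopf algebras. In particular, the Etingof–Kazhdan quantization of $\mathfrak g$ is independent of the associator up to isomorphism.*

Only Theorem C uses the Deligne–Drinfeld theorem. The structures in these theorems are ungraded. For a $C^\infty$ Poisson structure, Theorem A gives triviality of the Taylor series at each point. I do not prove that a global $C^\infty$ trivialization exists.

**Method.** Graph cocycles vanish in formal Darboux coordinates. This gives a rational trivialization of $\gamma(\pi)$, canonical up to a rational Hamiltonian. Logarithmic Darboux coordinates remove its poles along any one divisor. The obstruction to removing all poles at once lives in codimension two. There the Poisson structure can be blown up until it has logarithmic Darboux coordinates.

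The formal geometry is that of Gelfand–Kazhdan and Fedosov, as used in [K2, DRW]. A precedent for the result is Duflo's observation that odd wheels act trivially on invariant polynomials of ordinary Lie algebras (see [DRW]).

## 2. Charts and boundaries

Write $K$ for the fraction field of $R$, and $d_\pi=[\pi,\cdot\,]$. Any $n$ elements of $R$ with invertible Jacobian form another coordinate system. In a local chart, (J) says that any regular system of parameters extends to a coordinate system.

We often use the fact that, in characteristic zero, a derivation preserving an ideal preserves its minimal primes. The next lemma is a form of the classical Jacobian criterion; compare [M, §30].

**Lemma 1.** *If $R$ is a chart, so are its localizations $R_{\mathfrak p}$, their completions, $R[t]$ and $R[[\hbar]]$.*

*Proof.* To treat $R_{\mathfrak p}$, we may assume that $R$ is local with regular parameters $x^1,\dots,x^d$. The common kernel $\kappa$ of $\partial_1,\dots,\partial_d$ in $\widehat R$ is a coefficient field.

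Let $r$ be the rank modulo $\mathfrak p$ of the matrix $(\partial_if)_{i\le d,\,f\in\mathfrak p}$. Its kernel gives $d-r$ independent derivations of $R/\mathfrak p$. They extend to independent continuous $\kappa$-derivations of $\widehat R/\mathfrak q$, where $\mathfrak q$ is a minimal prime of $\mathfrak p\widehat R$. This domain is finite over a power series ring over $\kappa$ in at most $d-\operatorname{ht}\mathfrak p$ variables. Hence $r\ge\operatorname{ht}\mathfrak p$, which is (J) for $R_{\mathfrak p}$.

Completion preserves (J). The maximal ideals of $R[[\hbar]]$ are the ideals $(\mathfrak m,\hbar)$. A maximal ideal of $R[t]$ is locally generated by a prime of $R$ and a polynomial that is separable over its residue field. Condition (J) follows in both cases. ∎

Let $R$ be a local chart with a Poisson structure $\pi$. A **boundary** is a product $D=x^1\cdots x^r$ of distinct members of a regular system of parameters, each generating a Poisson ideal. We allow $D=1$. Extend these elements to a coordinate system and put
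$$T_D=\bigoplus_{i\le r}R\,x^i\partial_i\ \oplus\ \bigoplus_{i>r}R\,\partial_i.$$
Then $\pi\in\Lambda^2T_D$. Let $I_j(D)$ be the ideal generated by the coefficients of the exterior power $\pi^j$ in a basis of $\Lambda^{2j}T_D$. The boundary is **monomial** if every nonzero $I_j(D)$ is generated by one monomial in $x^1,\dots,x^r$.

## 3. Changing formal coordinates

### The action of graphs

Write polyvector fields as functions of $u^i$ and of odd variables $\psi_i=\partial/\partial u^i$ of degree one. To evaluate a graph on $m$, place $m$ at every vertex, apply
$$\sum_i\left(\partial_{\psi_i}\otimes\partial_{u^i}+\partial_{u^i}\otimes\partial_{\psi_i}\right)$$
along every edge, and multiply. Coefficients may lie in any commutative dg algebra. The basic property of this action is the following [K1, W1].

**(G)** If $m$ has degree two and $dm+\frac12[m,m]=0$, then a cocycle $\gamma$ gives an element $\gamma(m)$ closed under $d+[m,\cdot\,]$. A coboundary gives an exact element.

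Every degree zero cocycle of connected graphs, with arbitrary valences and with tadpoles allowed, is cohomologous to one whose vertices are at least trivalent [W1]. We may therefore assume that $\gamma$ is at least trivalent, with $N\ge4$ vertices and $2N-2$ edges. Then terms of $m$ of polynomial degree at most two in $(u,\psi)$ do not contribute to $\gamma(m)$. Also, $\gamma$ commutes with linear changes of $u$.

### Jets

Put $J=K[[w^1,\dots,w^n]]$. Define the Taylor map on polyvector fields by
$$\tau(f)=\sum_\alpha\partial^\alpha f\,\frac{w^\alpha}{\alpha!},\qquad \tau(\partial_i)=\frac{\partial}{\partial w^i}.$$
Set $\Pi=\tau(\pi)$.

Introduce parameters $s=(s_1,\dots,s_l)$. Let $B=K[s]\otimes\Lambda(dx,ds)$ with its de Rham differential. Let $W$ be the algebra of polyvector fields in $w$ with coefficients in $B[[w]]$. It carries the differentials
$$\nabla=d-\sum_i dx^i\frac{\partial}{\partial w^i},\qquad d_W=\nabla+[\Pi,\cdot\,].$$
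We have $\nabla\tau=0$. For another coordinate system $y$ on $K$, the same formulas hold with $\tau(y^i)-y^i$ in place of $w^i$.

Define a $K[s,ds]$-algebra map $\operatorname{pr}:W\to k[s,ds]\otimes\Lambda T_K$ by
$$w^i\mapsto0,\qquad \partial/\partial w^i\mapsto\partial_i,\qquad dx^i\mapsto d_\pi x^i.$$

**Lemma 2.** $\operatorname{pr}\circ\, d_W=(d_s+d_\pi)\circ\operatorname{pr}$.

*Proof.* Both sides are derivations along $\operatorname{pr}$, so it suffices to check generators. They agree on the image of $\tau$, which includes $\partial/\partial w^i$, because $\operatorname{pr}\tau=\mathrm{id}$. They agree on $f\in K$ because $\operatorname{pr}(df)=d_\pi f$. They clearly agree on $dx^i$, $s_j$ and $ds_j$. Finally, $d_Ww^i=-dx^i+\tau(d_\pi x^i)$ is killed by $\operatorname{pr}$. ∎

### Gauges

A **gauge** is a system $u=(u^1,\dots,u^n)$ of generators of the ideal $(w)\subset J$, taken up to $\mathrm{GL}_n(K)$. The **coordinate gauge** of $x$ is $w$. A gauge is **Darboux** if $\Pi$ has constant coefficients in it, that is, $\{u^i,u^j\}\in K$.

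For a local chart with boundary $D=x^1\cdots x^r$, put $v^i=w^i/x^i$ for $i\le r$ and $v^i=w^i$ otherwise. The ring
$$J_D=R[[v]]\subset J$$
is topologically generated by $R$, $\tau(R)$ and the elements $\tau(x^i)/x^i=1+v^i$ for $i\le r$. It therefore depends only on $R$ and the divisor $D$. A gauge is **$D$-regular** if it has a representative $u$ with $R[[u]]=J_D$.

**Proposition 3.** *There are functions of one, two and three gauges,*
$$Q(g_0)\in\Lambda^2T_K,\qquad X(g_0,g_1)\in T_K,\qquad h(g_0,g_1,g_2)\in K,$$
*such that, with subscripts denoting the arguments,*
$$Q_1-Q_0=d_\pi X_{01},\tag{1}$$
$$X_{12}-X_{02}+X_{01}=d_\pi h_{012},\tag{2}$$
$$h_{123}-h_{023}+h_{013}-h_{012}=0.\tag{3}$$
*They have the following properties.*

*(a) For the coordinate gauge, $Q=\gamma(\pi)$.*

*(b) They vanish when all their arguments are Darboux.*

*(c) They lie in $\Lambda^2T_D$, $T_D$ and $R$ when all their arguments are $D$-regular.*

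*(d) If $x^i$ is a Casimir and $g_0,g_1$ both have representatives with $u^i=w^i$, then $X(g_0,g_1)$ annihilates $x^i$.*

*Proof.* Let $u$ be a family of formal coordinates with coefficients in $K[s]$. Let $d_u$ be the differential acting on coefficients in these coordinates. Then $d_W=d_u+[m_u,\cdot\,]$, where
$$m_u=\Pi+A_u,\qquad A_u=\sum_i(\nabla u^i)\,\psi_i.$$
The identities $\nabla^2=0$, $\nabla\Pi=0$ and $[\Pi,\Pi]=0$ say that $m_u$ satisfies the Maurer–Cartan equation. Evaluate $\gamma$ in the coordinates $u$. By (G) and Lemma 2,
$$c(u)=\operatorname{pr}\gamma(m_u)$$
is a cocycle of total degree two for $d_s+d_\pi$. It is compatible with polynomial substitutions in $s$. A change of $u$ by $\mathrm{GL}_n(K)$ adds a linear vector field to $m_u$, so it does not change $c(u)$.

Given a gauge $u$ and a family $u'=F(u)$, define their cone by
$$u*_su'=s^{-1}F(su).$$
It equals $u'$ at $s=1$ and is a linear change of $u$ at $s=0$. For gauges $g_0,\dots,g_l$, integrate the $l$-form component of
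$$c\big(g_0*_{s_1}(g_1*_{s_2}(\cdots*_{s_l}g_l))\big)$$
over $[0,1]^l$. For $l=0,1,2$ call the results $Q$, $X$ and $-h$. For $l=3$ the result is zero by degree.

The face $s_i=1$ omits $g_{i-1}$, and the face $s_l=0$ omits $g_l$. On every other face the family is independent of one of the remaining parameters. Stokes' formula gives (1)–(3).

(a) Here $A_w$ is constant, so $\gamma(m_w)=\gamma(\Pi)=\tau(\gamma(\pi))$.

(b) If $u$ is Darboux, the brackets of the functions $s^{-1}F^i(su)$ are those of the $F^i$, evaluated at $su$. Thus cones of Darboux gauges are Darboux. In such a family $\Pi$ has degree two in $(u,\psi)$, so $\gamma(m_u)=\gamma(A_u)$. This vanishes: the $N$ vertices supply $N$ factors $\psi$, while the edges remove $2N-2>N$ of them.

(c) A cone of $D$-regular gauges is a coordinate system on $R[s][[v]]$. For $i\le r$,
$$\tau(x^i\partial_i)=(1+v^i)\,\partial/\partial v^i,\qquad \nabla v^i=-(1+v^i)\,dx^i/x^i.$$
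Hence $m_u$ and $\gamma(m_u)$ have coefficients in the algebra generated by $R[s,ds]$ and the one-forms dual to $T_D$. The map $\operatorname{pr}$ sends these one-forms into $T_D$, because $\pi\in\Lambda^2T_D$. It also sends each $\psi_i$ into $T_D$.

(d) Throughout the cone, $u^i=w^i$. So $\psi_i$ occurs in $m_u$ only in the constant term $-dx^i\psi_i$, and does not occur in $\gamma(m_u)$. The images under $\operatorname{pr}$ of the other $\psi_j$ and of all $dx^j$ annihilate $x^i$. ∎

## 4. Logarithmic Darboux coordinates

**Lemma 4.**

*(a) If $D$ is a monomial boundary of a local chart, there is a $D$-regular Darboux gauge.*

*(b) For any chart there are $f\ne0$ and a Darboux gauge that is a coordinate system on $R[1/f][[w]]$. It can be chosen with $u^i=w^i$ for every Casimir coordinate $x^i$.*

*(c) Let the chart be a discrete valuation ring with uniformizer $x$. If $1$ is a monomial boundary and $x$ is a boundary, then some Darboux gauge is regular for both.*

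*Proof.* (a) The map $\tau$ multiplies each monomial in the boundary variables by a unit of $J_D$. So the coefficient ideal of each $\Pi^j$ in $J_D=R[[u]]$ is generated by an element $a_j\in R$. We show by induction on $n$ that any $R$-linear Poisson structure with this property can be made constant. The argument follows Weinstein's splitting theorem.

Suppose $\Pi\ne0$. Dividing it by $a_1$ preserves the hypothesis. We may therefore assume that $\{u^1,u^2\}$ is a unit. Put $p=u^1$ and solve $\{p,q\}=1$ with $q\in(u^2)$, recursively in powers of $u^2$. The operators $\operatorname{ad}_p=\{p,\cdot\,\}$ and $\operatorname{ad}_q$ commute, and both kill
$$\sigma(f)=\sum_{i,j\ge0}\frac{(-q)^ip^j}{i!\,j!}\operatorname{ad}_p^i\operatorname{ad}_q^jf.$$
In the coordinates $p,q,\sigma(u^3),\dots,\sigma(u^n)$ we have $\Pi=\partial_p\wedge\partial_q+\Pi'$. By the Jacobi identity, $\Pi'$ involves only the last $n-2$ coordinates.

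The coefficients of $\Pi^j$ generate the same ideal as those of $(\Pi')^{j-1}$. Setting $p=q=0$ shows that $\Pi'$ satisfies the hypothesis, and induction applies.

(b) Apply this construction over $K$, taking every nonzero $a_j$ equal to $1$. It inverts only finitely many elements and leaves Casimir coordinates unchanged.

(c) Take $x^1=x$. Part (a) gives $1$-regular coordinates $(p_i,q_i,c_j)$ with $\Pi=\sum\partial_{p_i}\wedge\partial_{q_i}$. The element $f=\tau(x)=x+w^1$ generates a Poisson ideal of $J_1$. Hence all its derivatives in $p$ and $q$ are divisible by $f$. Taylor's formula gives
$$f|_{p=q=0}=\varepsilon f,\qquad \varepsilon\in J_1,\quad \varepsilon(0)=1.$$

Put $u^1=\varepsilon f-x$. This depends only on the $c_j$, and its linear part is $w^1$ modulo $x$. It can therefore replace one of the $c_j$, giving a $1$-regular Darboux gauge $u$.

The elements $u^1/x=\varepsilon(1+v^1)-1$ and $u^2,\dots,u^n$ lie in $J_x$. Their Jacobian with respect to $v$ at the origin is block triangular and invertible modulo $x$. So $u$ is also $x$-regular. ∎

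## 5. Potentials

Let $\mathcal E$ be the set of Darboux gauges. A **potential** for a gauge $g$ is a function $\phi:\mathcal E\to K$ satisfying
$$\phi(e')-\phi(e)=h(e,e',g).$$
By (3) and Proposition 3(b), potentials exist. They form a torsor $P(g)$ under $K$. By (1) and (2), the vector field
$$\eta_\phi=X(e,g)-d_\pi\phi(e)\tag{4}$$
is independent of $e$ and satisfies $d_\pi\eta_\phi=Q(g)$. We must find a potential for which it has no poles.

Define **transport** $P(g)\to P(g')$ by
$$\phi'(e)=\phi(e)-h(e,g,g').$$
Equations (2) and (3) show that $\phi'$ is a potential and give two rules:

* $\eta_{\phi'}=\eta_\phi+X(g,g')$.
* Transport from $g$ to $g''$ through $g'$ differs from direct transport by $-h(g,g',g'')$.

For a Darboux gauge, the zero function is a potential and its vector field is zero. Transport between Darboux gauges preserves the zero potential.

### Integrality along a divisor

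Let $V$ be the localization of a chart at a height one prime, with uniformizer $x$. Its boundaries are $1$ and possibly $x$. At least one is monomial. Indeed, if $1$ is not monomial, some Poisson ideal $I_j(1)$ equals $(x^m)$ with $m>0$. Then $x$ is a boundary, and it is automatically monomial.

Fix a boundary $D$. By Proposition 3(c), transport identifies the sets $P(g)/V$ for all $D$-regular gauges $g$, compatibly with composition. If there are two boundaries, some gauges are regular for both, for example a coordinate gauge with $x^1=x$. Any such gauge identifies the two resulting sets. The identification is independent of this choice, since the same transport maps are used for both boundaries. We obtain one torsor $P_V$ under $K/V$.

Choose a monomial boundary and a Darboux gauge regular for it. Its zero potential defines a point $0_V\in P_V$. This point is independent of the gauge, and by Lemma 4(c) it is independent of the boundary.

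Let $g$ be regular for a boundary of $V$. Call $\phi\in P(g)$ **integral at $V$** if it represents $0_V$. The first transport rule and Proposition 3(c) give
$$\phi\text{ integral at }V\quad\Longrightarrow\quad\eta_\phi\in T_V.\tag{5}$$

A potential for the coordinate gauge of a chart $R$ is **integral** if it is integral at every height one prime. Call $R$ **unobstructed** if such a potential exists. By transport, this does not depend on the coordinates. Since $R$ is normal, two integral potentials differ by an element of $R$.

For an arbitrary potential $\phi$, define its **polar part** $\delta_V\in K/V$ by requiring $\phi-\delta_V$ to be integral at $V$. By Lemma 4(b), only finitely many polar parts are nonzero.

**Lemma 5.**

*(a) A local chart with a monomial boundary is unobstructed.*

*(b) Let $R\subset R'$ be charts with the same coordinates and compatible derivations and Poisson structures. The polar parts of a potential over $R'$ are the images of its polar parts over $R$.*

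*(c) A chart is unobstructed if all its localizations at height two primes are. A local chart is unobstructed if its completion is.*

*Proof.* (a) Use coordinates adapted to the boundary. Transport the zero potential of the gauge in Lemma 4(a) to the coordinate gauge. At each height one prime, both gauges are regular for the localized boundary, which is monomial. The result is integral by definition.

(b) A potential is determined by its value at one Darboux gauge, so it extends uniquely to the larger field. Let $V'$ be the localization of $R'$ at a height one prime, with contraction $\mathfrak p$ to $R$. The gradients of the elements of $\mathfrak p$ are proportional in the residue field of $V'$. By (J), $\operatorname{ht}\mathfrak p\le1$.

If $\mathfrak p=0$, then $K\subset V'$ and the polar part is zero. Otherwise, (J) shows that a uniformizer of $R_{\mathfrak p}$ is a uniformizer of $V'$. Monomial boundaries and regular Darboux gauges then remain such over $V'$, so integrality is preserved.

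(c) Fix a potential, and choose $f\ne0$ annihilating all its polar parts. The ring $R/f$ is Cohen–Macaulay. The classes $f\delta_V\in V/fV$ define an element $\zeta$ of its total ring of fractions. The chart is unobstructed exactly when $\zeta\in R/f$.

By Serre's condition $S_2$, this can be tested at primes of $R/f$ of height at most one. These have height at most two in $R$. For local $R$, it can also be tested after completion, by (b) and faithful flatness. ∎

## 6. Codimension two

**Proposition 6.** *Every two-dimensional local chart with a Poisson structure is unobstructed.*

The number $n$ of coordinates is arbitrary. We write them as $(x,y,z)$, where $\mathfrak m=(x,y)$ and $z$ stands for the other $n-2$ coordinates.

### Step 1: obstructed points can be blown up

*If $R$ is obstructed, then $\{\mathfrak m,R\}\subset\mathfrak m$ and $\{x,y\}\in\mathfrak m^2$.*

Suppose some Poisson vector field $Z\in T_R$ does not preserve $\mathfrak m$. Then $Z$ preserves no $\mathfrak m$-primary ideal. We show that $R$ has a monomial boundary.

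If $1$ is not monomial, choose a nonzero proper ideal $I_j(1)$. It is preserved by all Poisson vector fields, and so are its minimal primes. Such a prime cannot be $\mathfrak m$, so it is a principal Poisson prime $(f)$.

The ideal $(f,\partial_1f,\dots,\partial_nf)$ is preserved by $Z$. By (J) it is strictly larger than $(f)$, so it equals $R$. Thus $f$ is a regular parameter and a boundary.

Since $Z\in T_f$, it preserves each $I_j(f)$. If this ideal is nonzero, write it as $f^m\mathfrak a$ with $\mathfrak a\not\subset(f)$. Then $Z$ preserves $\mathfrak a+(f)$, which forces $\mathfrak a=R$. So $f$ is monomial, contradicting Lemma 5(a).

Thus all Poisson vector fields preserve $\mathfrak m$. Hamiltonian fields give $\{\mathfrak m,R\}\subset\mathfrak m$. The modular field $\sum_{i,j}\partial_i\{x^i,x^j\}\,\partial_j$ is also Poisson. Modulo $\mathfrak m$, its values on $y$ and $x$ are $\partial_x\{x,y\}$ and $-\partial_y\{x,y\}$. Both vanish, so $\{x,y\}\in\mathfrak m^2$.

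### Step 2: an obstruction survives a blow-up

Let $R$ be obstructed. Let $Y\to\operatorname{Spec}R$ be the blow-up of $\mathfrak m$, with exceptional curve $E$. On the affine piece $R[t]$ with $t=y/x$, use the coordinates $(x,t,z)$. Their dual derivations are
$$\partial_x+t\partial_y,\qquad x\partial_y,\qquad\partial_z.$$
A closed point of $E$ is defined by $x$ and a separable polynomial in $t$. Its local ring is therefore a two-dimensional chart. By Step 1,
$$\{x,z\}\in(x),\qquad\{x,t\}=\frac{\{x,y\}}x\in(x),\qquad\{t,z\}=\frac{\{y,z\}-t\{x,z\}}x\in R[t].$$
So $\pi$ lifts to $Y$, and $E$ is a Poisson divisor.

*Some closed point of $Y$ is obstructed.*

Suppose not. Let $g$ be the coordinate gauge of $(x,y,z)$. It is $1$-regular at every prime divisor other than $E$. At $E$ it is regular for the boundary $x$. Indeed,
$$\frac{\tau(t)}t=\frac{1+w^y/y}{1+w^x/x}$$
shows that $(w^x/x,\,w^y/y,\,w^z)$ is a coordinate system on $J_x$. A potential for $g$ thus has polar parts $\delta_V$ at all prime divisors of $Y$.

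At a closed point of $Y$, choose coordinates including an equation of $E$, and an integral potential for their gauge. At each divisor through the point, this gauge and $g$ are regular for a common boundary. Transport to $g$ therefore preserves integrality. So, near each closed point, the polar parts $\delta_V$ are those of a single rational function.

Since $H^1(Y,\mathcal O_Y)=0$, they are the polar parts of a single rational function on all of $Y$. Subtracting it gives an integral potential for $R$, a contradiction.

### Step 3: the process terminates

If Proposition 6 fails, we obtain an infinite sequence $R_0\subset R_1\subset\cdots$ of obstructed charts, each a point of the blow-up of the preceding one. By Lemma 5, neither $R_i$ nor $\widehat R_i$ has a monomial boundary. We derive a contradiction by a Newton polygon argument, of the kind used to reduce singularities of plane foliations.

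For $i\ge1$, the reduced total exceptional divisor is a boundary of $R_i$. Call $R_i$ **free** if this divisor has one component, and a **corner** if it has two.

**Case 1: eventually all points are corners.** In the completions $\kappa[[x,y]]$, with boundary $xy$, every step is one of the substitutions $y\mapsto xy$ or $x\mapsto xy$. The basis $x\partial_x,y\partial_y,\partial_z$ changes by an invertible integer matrix. Hence the ideals $I_j(xy)$ are simply extended at each step.

Each of their finitely many generators is a finite sum of distinct monomials multiplied by units. Any two monomials eventually become comparable under divisibility. Indeed, as long as their ratio remains of the form $x^ay^{-b}$ with $a,b>0$, each substitution decreases $a+b$. So all nonzero $I_j(xy)$ eventually become principal monomial ideals, a contradiction.

**Case 2: eventually all points are free and have the same residue field $\kappa$.** Renumber so that this holds from $R_0$ on. The parameters of $R_i$ are $x$ and $y_i$, where $x$ is the boundary and $y_{i+1}=y_i/x-c_i$ with $c_i\in R_0$. Put
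$$\hat y=y_0-\sum_{i\ge0}c_ix^{i+1}\in\widehat R_0.$$
Then $x$ and $\hat y/x^i$ are regular parameters of $\widehat R_i$.

For $f\in\widehat R_0$ we have $\{f,\hat y\}\in x^i\widehat R_i$, because $x^i\widehat R_i$ is a Poisson ideal containing $\hat y$. Its image in
$$\widehat R_0/(\hat y)=\widehat R_i/(\hat y/x^i)=\kappa[[x]]$$
is thus divisible by every power of $x$, and vanishes. So $x\hat y$ is a boundary. With this boundary all subsequent points are corners, and the argument of Case 1 applies.

**Case 3: neither of these occurs.** There are infinitely many free points. Fix $j$ with $\pi^j\ne0$. At a free point $R$ with boundary $x$, write $\pi^j=x^mP$, where $P\in\Lambda^{2j}T_x$ is not divisible by $x$. Let $\mu$ be the least order of a coefficient of $P$ in the discrete valuation ring $R/(x)$. Thus $\mu=0$ means $I_j(x)=(x^m)$.

Let $R'$ be the next free point, with invariant $\mu'$. Choose $y$ so that the strict transform of $y=0$ misses the point immediately following $R$. All blow-ups between $R$ and $R'$ are then at crossings of the total transform of $xy=0$.

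The last exceptional curve corresponds to a monomial valuation with
$$\operatorname{val}(x)=a,\qquad\operatorname{val}(y)=b,\qquad\gcd(a,b)=1.$$
Here $a\ge2$ unless $R'$ immediately follows $R$. The curve has coordinate $t=y^a/x^b$. The point $R'$ satisfies $t\ne0,\infty$; let $\ell$ be its degree over the residue field of $R$. We claim that
$$\mu'\le\frac{\mu}{a\ell}.\tag{6}$$

The fields $x\partial_x,y\partial_y,\partial_z$ form a basis of logarithmic fields at $R'$. In this basis, each coefficient of $yP$ is $f$ or $yf$, where $f$ is the corresponding coefficient of $P$. Choose one of least valuation.

Some coefficient of $P$ has order $\mu$ modulo $x$, and so has valuation at most $b\mu$. If the minimum is attained by a coefficient of the form $yf$, choose that one; then $\operatorname{val}(f)\le b\mu$. Otherwise the chosen $f$ satisfies $\operatorname{val}(f)<b(\mu+1)$.

In both cases the initial form of $f$ has degree at most $\mu$ in $y$. It is therefore a monomial times a polynomial in $t$ of degree at most $\mu/a$. Its order at $R'$ is at most $\mu/(a\ell)$, which proves (6).

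Since we are not in Case 2, $a\ell\ge2$ infinitely often. Hence eventually $\mu=0$ for every $j$ with $\pi^j\ne0$, and the boundary is monomial. This contradiction proves Proposition 6. ∎

## 7. Proofs of Theorems A and B

**Proof of Theorem A.** By Proposition 6 and Lemma 5(c), the coordinate gauge has an integral potential $\phi$. By (5) and normality, $\eta_\phi\in T_R$. By Proposition 3(a), $d_\pi\eta_\phi=\gamma(\pi)$.

In (4), use the Darboux gauge of Lemma 4(b). Proposition 3(d) shows that $\eta_\phi$ annihilates the Casimir coordinates.

For an analytic manifold with an affine atlas, take a cover by interiors of closed coordinate cubes or polydiscs. Choose an integral potential on each. Affine changes of coordinates preserve the coordinate gauge. By Lemma 5(b), on every small cube or polydisc in an overlap the two potentials differ by an analytic function. These differences form a Čech cocycle. It is a coboundary by Cartan's Theorem B, in its Stein or real-analytic form. After correcting the potentials, their vector fields agree on overlaps. ∎

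**Proof of Theorem B.** An element of $\mathrm{GRT}_1$ acts by the exponential of a degree zero cocycle $\sum_{N\ge4}\gamma_N$, where $\gamma_N$ is a cocycle with $N$ vertices. It sends $\pi$ to the value at $t=1$ of the solution of
$$\dot\pi_t=\sum_N\gamma_N(\pi_t),\qquad\pi_0=\pi.$$
The solution is polynomial in $t$ at each order in $\hbar$. Thus $P=\pi_t/\hbar$ is a Poisson structure on the chart $R[t][[\hbar]]$, with Casimir coordinates $t$ and $\hbar$.

Theorem A gives $\gamma_N(P)=[P,\eta_N]$ with $\eta_N\in T_R[t][[\hbar]]$. Therefore
$$\dot\pi_t=\Big[\pi_t,\ \sum_N\hbar^{N-1}\eta_N\Big].$$
The time-ordered exponential of this vector field converges $\hbar$-adically. It gives a gauge equivalence between $\pi_0$ and $\pi_1$.

By [D], any two stable formality morphisms are homotopic after precomposing one of them with such an exponential. Homotopic $L_\infty$-morphisms induce the same map on gauge equivalence classes. The two star products are therefore equivalent. ∎

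## 8. Lie bialgebras

We identify the obstruction to trivializing a flow on $\mathfrak g$ with values at the origin of Kontsevich flows, and then apply Theorem A. The geometric motivation is the action of a Poisson–Lie group on itself by left and right translations.

### Conventions and cited results

Let $q^a,p_a$ be graded variables with $|q^a|+|p_a|=2$ and $\{p_a,q^b\}=\delta_a^b$. Let $E$ now denote a commutative dg algebra. A Maurer–Cartan element is a degree three element $\nu\in E[q,p]$ with $d\nu+\frac12\{\nu,\nu\}=0$. Put $d_\nu=d+\{\nu,\cdot\,\}$.

A directed graph acts by placing $\nu$ at its vertices. Each edge applies $\partial_{p_a}$ at its tail and $\partial_{q^a}$ at its head, summed over $a$ with Koszul signs. Connected directed graphs form the dg Lie algebra $\mathsf{dGC}_3$. A graph with $N$ vertices and $e$ edges has degree $3(N-1)-2e$. The analogue of (G) holds. Conversely, for both this complex and $\mathsf{GC}_2$, a combination of graphs whose values are always closed is a cocycle, since graphs act faithfully in large dimension.

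Graphs without directed cycles form the subalgebra $\mathsf{OGC}_3$.

When all variables have degree one, write $(q,p)=(\theta,\xi)$. A Lie bialgebra is a cubic Maurer–Cartan element over $k$ with $\nu(0,\xi)=\nu(\theta,0)=0$. Its trivial infinitesimal deformations are the elements $\{\nu,G\}$ with $G$ bilinear in $\theta$ and $\xi$. A degree zero cocycle $\omega\in\mathsf{OGC}_3$ acts by $\dot\nu=\omega(\nu)$.

We use four known results.

1. There is a Lie algebra isomorphism $H^0(\mathsf{OGC}_3)\cong\mathfrak{grt}_1$ taking loop order to weight [W2, MWW].
2. In loop order at least two, $\mathsf{dGC}_3$ is quasi-isomorphic to the complex of at least trivalent undirected graphs [W1, in particular Appendix K]. These have degree at most $-3$. Hence $H^{-1}(\mathsf{dGC}_3)=0$ in these loop orders.
3. The Lie algebra $\mathfrak{grt}_1$ is topologically generated in odd weights $3,5,7,\dots$. This is part of the Deligne–Drinfeld conjecture, proved by OpenAI in 2026; see [W3].
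4. For any two universal quantizations $U,U'$, there are degree zero cocycles $\omega_w\in\mathsf{OGC}_3$ of loop order $w$ such that $U'(\mathfrak g)\cong U\big(\exp(\sum_w\hbar^w\omega_w)\,\mathfrak g\big)$ [MW2].

### Universal formulas

A **universal formula of loop order $w$** is an expression $F(\nu)\in E[\theta,\xi]$ given by a linear combination of connected directed graphs with $w$ loops and with legs. Vertices carry Taylor coefficients of $\nu$ at the origin, edges contract indices, and legs carry $\theta$ or $\xi$. Tadpoles are allowed.

All constructions below are formal power series in $\nu$. For a Lie bialgebra, a formula of fixed degree and loop order is a homogeneous polynomial in $\nu$, so convergence is not an issue.

Let $a$ have degree two, with $L_a=\{\cdot\,,a\}$ locally nilpotent. The gauge transform
$$\nu^a=e^{L_a}\nu+\frac{e^{L_a}-1}{L_a}\,da$$
is a Maurer–Cartan element, and $e^{L_a}$ intertwines $d_\nu$ with $d_{\nu^a}$.

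Suppose $F$ is a graph cocycle, or a universal formula whose values are always closed. Apply it to $\nu^{ta}$ over $E[t,dt]$ and integrate the $dt$-component. This gives
$$e^{-L_a}F(\nu^a)-F(\nu)=d_\nu\int_0^1e^{-tL_a}F(\nu^{ta}).\tag{7}$$

**Lemma 7.** *Let $F$ be a universal formula of degree two and loop order at least two. If its values are always closed, then they are always exact.*

*Proof.* Write $z=(\theta,\xi)$. Take $E'=(E[z],d_\nu)$ as the coefficient algebra, and consider $\nu(y)$ in a second copy $y$ of the variables. Substitution of $y=z$ is a chain map to $E'$.

Choose $a$ linear in $y$ with $e^{L_a}y=y+z$. Then substitution of $y=0$ is a chain map for $d_{\nu^a}$. So $\nu^a$ has no term linear in $y$. Its higher terms are those of $\nu(y+z)$.

Consequently $F(\nu^a)|_{y=0}=F_0(\nu)$, where $F_0\in\mathsf{dGC}_3$ consists of the graphs of $F$ without legs or univalent vertices. Equation (7) at $y=z$ shows that $F_0(\nu)-F(\nu)$ is exact. Hence $F_0$ is a cocycle. It has degree $-1$, so it is a coboundary by result 2. ∎

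### The main construction

**Lemma 8.** *Let $\omega\in\mathsf{OGC}_3$ be a degree zero cocycle of odd loop order $w\ge3$. There is a universal formula $\beta$ of loop order $w$ with*
$$d_\nu\beta(\nu)=\omega(\nu),$$
*such that $\beta(\nu)|_{\theta=0}$ is exact in $k[\xi]$ for every Lie bialgebra $\nu$.*

*Proof.* Take variables $q=(\theta_1,\theta_2,x,\psi)$ of degrees $(1,1,0,1)$, each indexed like $\theta$. Write $p=(\xi_1,\xi_2,p_x,p_\psi)$ for their conjugates. For a degree two function $m(q)$, write $\partial m=\{p,m\}$.

Let $\nu_0=\pm\sum_i p_{x^i}p_{\psi_i}$, with the sign chosen so that $\nu_0(\partial m)=\frac12[m,m]$ for the Schouten bracket in $(x,\psi)$. Put
$$\tilde\nu=\nu(\theta_1,\xi_1)-\nu(\theta_2,-\xi_2)+\nu_0.$$
This is a Maurer–Cartan element, and $\tilde\nu^m=\tilde\nu(q,p+\partial m)+dm$. Define
$$H(m)=\tilde\nu^m|_{p=0},\qquad D_mf=(d_{\tilde\nu^m}f)|_{p=0}\quad\text{for }f=f(q).$$
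The Maurer–Cartan equation for $\tilde\nu^m$ gives $D_mH(m)=0$. The Hamilton–Jacobi equation $H(m)=0$ is the equation underlying the two-coloured graph complex of [MWW].

**Step 1: solving $H(m)=0$.** Put $m_0=\sum_i(\theta_1^i-\theta_2^i)\psi_i$. Up to sign, $d_0=[m_0,\cdot\,]$ is the de Rham differential in $x$, with $\theta_1-\theta_2$ in the role of $dx$.

Let $r$ be the substitution $x=0$, $\theta_2=\theta_1$. The usual Poincaré homotopy $\mathsf h$ has image in the ideal $(x)$, anticommutes with $d$, and satisfies
$$d_0\mathsf h+\mathsf hd_0=1-r,\qquad\mathsf h^2=0.$$
Define $m=m_0+m'$ recursively in powers of $\nu$ by
$$m'=-\mathsf h\big(H(m_0+m')-dm'-d_0m'\big).$$
This is a sum over trees, and it gives $\mathsf hH(m)=0$.

Since $m'\in(x)$, we have
$$r(\partial_{\theta_1}m)=\psi,\qquad r(\partial_{\theta_2}m)=-\psi,\qquad r(\partial_\psi m)=0.\tag{8}$$
Therefore $rH(m)=\nu(\theta_1,\psi)-\nu(\theta_1,\psi)=0$. Using $D_mH(m)=0$, we get
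$$H(m)=\mathsf hd_0H(m)=-\mathsf h(D_m-d-d_0)H(m).$$
The last operator raises the order in $\nu$, so $H(m)=0$.

**Step 2: defining $\beta$.** Because $H(m)=0$, the substitution $\lambda:p\mapsto\partial m$ intertwines $d_{\tilde\nu}$ with $D_m$. By (8), $D_m$ preserves the ideal $\ker r=(x,\theta_1-\theta_2)$.

The composite $r\lambda$ maps the subcomplex $E[\theta_1,\xi_1]$ isomorphically onto the quotient $E[\theta_1,\psi]$. We may thus regard $r$ as a chain map onto $(E[\theta,\xi],d_\nu)$.

Every graph of $\omega$ has a vertex with no outgoing edge. Since $\tilde\nu^m$ vanishes at $p=0$, so does $\omega(\tilde\nu^m)$. Applying $\lambda$ to (7) gives
$$\lambda\,\omega(\tilde\nu)=D_m\Gamma(\tilde\nu,m),\qquad
\Gamma(\tilde\nu,m)=-\int_0^1\omega(\tilde\nu^{tm})\big|_{p=(1-t)\partial m}.\tag{9}$$

The graphs of $\omega$ are connected, and $\omega(\nu_0)=0$. Replacing $\nu(\theta,\xi)$ by $-\nu(\theta,-\xi)$ produces one sign for each vertex and each edge. Their product is $(-1)^{w-1}=1$. Hence
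$$\omega(\tilde\nu)=\omega(\nu)(\theta_1,\xi_1)+\omega(\nu)(\theta_2,-\xi_2).$$
By (8), $r\lambda\,\omega(\tilde\nu)=2\omega(\nu)$. So
$$\beta(\nu)=\tfrac12\,r\,\Gamma(\tilde\nu,m)$$
satisfies $d_\nu\beta(\nu)=\omega(\nu)$.

In (9), replace $dm$ by $-\tilde\nu(q,\partial m)$. Then $\beta$ is obtained by substituting trees into the graphs of $\omega$. It is thus a universal formula of loop order $w$.

**Step 3: restricting to $\theta=0$.** Formula (9) applies equally to $\nu_0$ alone and any Maurer–Cartan polyvector field $\alpha(x,\psi)$. It shows that
$$\gamma(\alpha):=\Gamma(\nu_0,\alpha)$$
is always closed. All contractions in this expression use the tensor $\nu_0$, which is the edge operator of Section 3. Hence $\gamma$ is a finite degree zero cocycle of connected undirected graphs, to which Theorem A applies.

Now let $\nu$ be a Lie bialgebra. The term of $m$ of order $j$ in $\nu$ has degree $j$ in $x$, so $m$ is a formal power series in $x$. Put $\pi=m|_{\theta_1=\theta_2=0}$. By degree, $\pi$ is an ordinary bivector on $k[[x]]$. Since $\nu(0,\xi)=0$, the equation $H(m)=0$ says that $\pi$ is Poisson, and $D_m$ restricts to $d_\pi$.

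We claim that
$$\Gamma(\tilde\nu,m)|_{\theta_1=\theta_2=0}=\gamma(\pi).$$
At $\theta_1=\theta_2=0$, the element $\tilde\nu^{tm}$ equals $\nu_0^{t\pi}$, which is independent of $\xi_1,\xi_2$. Consider a term of $\omega(\tilde\nu^{tm})$ in which some edges differentiate in the variables $(\xi_i,\theta_i)$. There are no directed cycles, so some vertex is the tail of such an edge and the head of none. That vertex contributes zero at $\theta_1=\theta_2=0$. The remaining terms give $\gamma(\pi)$, proving the claim.

By Theorem A, $\gamma(\pi)$ is $d_\pi$-exact. Applying the chain map induced by $r$ shows that $\beta(\nu)|_{\theta=0}$ is exact. ∎

### Proof of Theorem C

Let $\omega$ be as in Lemma 8. Exchanging $\theta$ and $\xi$ preserves the bracket and reverses all arrows. Apply Lemma 8 to the reversed cocycle and exchange back. This gives a second universal primitive $\beta^*$ of $\omega$, for which $\beta^*(\nu)|_{\xi=0}$ is exact on every Lie bialgebra.

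By Lemma 7, $\beta(\nu)-\beta^*(\nu)$ is exact. So the restrictions of $\beta(\nu)$ to $\theta=0$ and to $\xi=0$ are both exact. Choose linear primitives $a(\xi)$ and $b(\theta)$ for them. Since $d_\nu$ preserves the ideals $(\theta)$ and $(\xi)$, the quadratic element
$$G=\beta(\nu)-d_\nu(a+b)$$
vanishes on both subspaces. Thus $G$ is bilinear in $\theta,\xi$, and
$$\omega(\nu)=\{\nu,G\}.$$

This holds over every extension field of $k$. Hence the polynomial vector field $\nu\mapsto\omega(\nu)$ is tangent to the $\mathrm{GL}(\mathfrak g)$-orbit of every Lie bialgebra structure.

The degree zero cocycles with this tangency property form a Lie subalgebra. It contains the coboundaries: a graph without directed cycles has a source and a sink, so its value on $\nu$ vanishes at $\theta=0$ and at $\xi=0$. It also contains all cocycles of odd loop order at least three. By results 1 and 3, it contains every homogeneous degree zero cocycle.

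It follows that $\exp(\sum_w\hbar^w\omega_w)$ moves $\nu$ along a formal arc inside its orbit. The orbit map is smooth in characteristic zero. The arc therefore lifts to an element of $\mathrm{GL}(\mathfrak g)(k[[\hbar]])$ congruent to the identity, which trivializes the deformation. Result 4 and the functoriality of universal quantization give $U'(\mathfrak g)\cong U(\mathfrak g)$. ∎
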